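# Bounds on the Size of Small Depth Circuits for Majority with Composite Moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every modulus that is not a prime power is strictly more useful for computing Majority than every prime power, at every constant depth $d\ge4$. If $m$ has $r\ge2$ distinct prime factors, then Majority on $n$ variables has depth $d$ circuits of AND, OR and $\mathrm{MOD}_m$ gates of size $\exp(\tilde O(n^{1/\kappa}))$, where $\kappa=2(r-1)(d-3)+3$. For $m=6$ the size is $\exp(\tilde O(n^{1/(2d-3)}))$, whereas a prime power modulus requires $\exp(\Omega(n^{1/(2d-4)}))$. The lower bound is due to Oliveira, Santhanam and Srinivasan [CCC'19] for the modulus 2, and we check that it holds for all prime powers. Chapman and Williams [ITCS'22] obtained such separations for moduli with at least three prime factors. Our contribution is an upper bound for which two prime factors suffice.

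## 1 Introduction and Results

Majority is a standard function for comparing models of constant depth circuits. With AND and OR gates only, its minimum size in depth $d$ is $\exp(\Theta(n^{1/(d-1)}))$, by the lower bound of Håstad [8] and the recent construction of Lecomte and Ramakrishnan [11]. When gates that count modulo $m$ are added, our knowledge depends on whether $m$ is a prime power.

For a prime power, the method of Razborov [14] and Smolensky [15] gives the lower bound $\exp(\Omega(n^{1/(2d-2)}))$. For $m=2$, Oliveira, Santhanam and Srinivasan [13] raised the exponent of $n$ to $1/(2d-4)$, and showed that this exponent is the correct one for $d=4$.

For other moduli no superpolynomial lower bound is known, so it is natural to ask whether the prime power bound is even true for them. Chapman and Williams [7] showed that it is false for suitable moduli with $r\ge3$ prime factors, such as 30 and 42. Among their upper bounds are: (i) the exponent $1/(r+d-3)$, using modular gates only, and (ii) the exponent $3/((r+3)(d-1)-3)$ for $d\equiv1\pmod 3$, $d\ge4$, when $m$ is squarefree and every prime factor of $\phi(m)$ divides $m$. For $m=6$ these exponents are $1/(d-1)$ and $3/(5d-8)$, and neither is below $1/(2d-4)$. This leaves open whether $\mathrm{MOD}_6$ gates give smaller circuits for Majority than parity gates do.

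We answer this question for every $d\ge4$ and every modulus. For any $m$ with $r\ge2$ distinct prime factors, we obtain the exponent

$$\frac1\kappa=\frac{1}{2(r-1)(d-3)+3}\le\frac1{2d-3}.$$

This improves both (i) and (ii) for all $d\ge4$, and it holds for every symmetric function. We also carry the lower bound of [13] over to all prime powers. Hence, for each $d\ge4$, the bound $\exp(\Omega(n^{1/(2d-4)}))$ holds for Majority *if and only if* the modulus is a prime power. We do not claim that $1/\kappa$ is optimal.

The construction combines several known ideas.

- Barrington, Beigel and Rudich [4] recover a sum from its residues modulo powers of different primes, each of which is given by a low degree polynomial.
- Idziak, Kawałek and Krzaczkowski [9], in their circuits for AND, pass sums from one layer to the next without evaluating them. This lets every layer use $r-1$ primes.
- As in the probabilistic polynomials of Alman and Williams [2], a sum of $D$ random bits only has to be located in a window of length about $\sqrt D$. The position of the window can be checked by sampling at several scales.

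The last idea squares the number of values that a layer can add, but it introduces errors. We remove them with two top layers, which also guess the weights of the input blocks. For two primes, it is this double use of the top layers that takes the exponent below $1/(2d-4)$.

Section 2 fixes the notation. Section 3 reduces exact computation to counting on random inputs. Section 4 proves the bounds, using three lemmas whose proofs are in the Appendix.

## 2 Notations and Definitions

The weight $|x|$ of a binary string $x$ is its number of ones. We write $[E]$ for 1 if $E$ holds and 0 otherwise, and put $\mathsf{Maj}_n(x)=[|x|\ge n/2]$. A function is *symmetric* if it depends only on $|x|$.

A $\mathrm{MOD}_m$ gate outputs 1 iff the sum of its inputs is divisible by $m$. An $\mathrm{AC}^0[m]$ circuit consists of AND, OR and $\mathrm{MOD}_m$ gates of unbounded fan-in. Constants, repeated wires and negations are free. The *size* is the number of gates. The *depth* of a gate is the largest number of gates on a path ending at it, so variables have depth 0. A single $\mathrm{MOD}_m$ gate can test whether an integer linear combination of earlier gates, plus a constant, is divisible by $m$.

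The modulus and the depth are constants, on which $O$ and $\Omega$ may depend, and $\tilde O$ hides powers of $\log n$. We assume that $n$ is sufficiently large and put $\lambda=\lceil\log_2n\rceil$.

Let $\mu_\rho$ be the distribution on $\{0,1\}^b$ with independent coordinates, each equal to 1 with probability $\rho$. We use two standard estimates. If $X$ is a sum of $D$ independent random bits, then Hoeffding's inequality gives

$$\Pr[\,|X-\mathbb EX|\ge u\,]\le2e^{-2u^2/D}.\tag{1}$$

For $0<\rho<1$ and an integer $0\le a\le b$,

$$\Pr_{y\sim\mu_\rho}[\,|y|=a\,]\ge\frac1{b+1}\exp\left(-\frac{(a-\rho b)^2}{\rho(1-\rho)b}\right).\tag{2}$$

This is the usual bound $e^{-b\,\mathrm{KL}(a/b\,\|\,\rho)}/(b+1)$, combined with $\mathrm{KL}\le\chi^2$.

## 3 Random Circuits

Let $I$ be a set of integers. A $(\rho,I)$-*counter* is a circuit $C$ on $b$ variables whose output is an AND gate and which satisfies

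$$\Pr_{y\sim\mu_\rho}\big[\,C(y)\ne[\,|y|\in I\,]\,\big]\le e^{-\lambda^2/5}.\tag{3}$$

A counter may behave arbitrarily on strings whose weight is far from $\rho b$. The next lemma shows that counters nevertheless suffice for exact computation. We feed them randomly chosen variables and constants, and take ANDs and ORs of independent copies. This way of building circuits is due to Valiant [16], and was used in constant depth by Ajtai and Ben-Or [1] and by Amano [3].

**Lemma 1.** *Let $\sqrt n\le b\le n$. Suppose that for every $\rho\in[1/4,3/4]$ and every $I$ there is an $\mathrm{AC}^0[m]$ circuit $C_{\rho,I}$ of depth $d-1$ and size at most $S$ that is a $(\rho,I)$-counter. Then every symmetric function $F$ on $n$ variables has an $\mathrm{AC}^0[m]$ circuit of depth $d$ and size $2^{O(\lambda n/b)}S$.*

**Proof** Put $\ell=\lfloor b/3\rfloor$, and split the variables into $k=\lceil n/\ell\rceil$ blocks of size at most $\ell$. We first build a random circuit that tests whether a block $z$ has a given weight $w\in\{0,\dots,\ell\}$.

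Extend $z$ to $\hat z\in\{0,1\}^b$ by appending $\ell$ ones and then zeros. Put

$$\rho=\frac{w+\ell}b,\qquad\Delta=|z|-w,\qquad\Gamma=2\sqrt{b\lambda}.$$

Then $\rho\in[1/4,3/4]$ and $|\hat z|=\rho b+\Delta$. By Eq. (2), each weight $a$ with $|a-\rho b|\le5\Gamma$ has probability at least $e^{-O(\lambda)}$ under $\mu_\rho$. Conditioning Eq. (3) on this weight gives:

$(*)$ If $|a-\rho b|\le5\Gamma$, then each $C_{\rho,I}$ errs on at most an $n^{-8}$ fraction of the strings of weight $a$.

Let $J$ be the set of integers within distance $\Gamma$ of $\rho b$. Define random circuits in the variables of $z$ as follows:

1. $\mathbf f^*$ is $C_{\rho,\{\rho b\}}$ applied to a uniformly random permutation of $\hat z$.
2. For $j=0,\dots,\lambda$, $\mathbf f_j$ is $C_{\rho,J}$ applied to a string $y^{(j)}$ whose coordinates are chosen independently. With probability $2^{-j}$, a coordinate is a uniformly chosen coordinate of $\hat z$. Otherwise it is a constant, equal to 1 with probability $\rho$.
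3. $\mathbf g_w$ is the AND of $\mathbf f^*,\mathbf f_0,\dots,\mathbf f_\lambda$.

For a fixed $z$, the string $y^{(j)}$ has distribution $\mu_{\rho'}$ with $\rho'b=\rho b+2^{-j}\Delta$. It is therefore uniform once its weight is given. By Eq. (1),

$$\Pr\big[\,\big||y^{(j)}|-\rho b-2^{-j}\Delta\big|\ge\Gamma\,\big]\le2e^{-8\lambda}\le2n^{-8}.\tag{4}$$

There are three cases.

- If $\Delta=0$, then by $(*)$ and Eq. (4) each of the $\lambda+2$ circuits rejects with probability at most $3n^{-8}$.
- If $0<|\Delta|<2\Gamma$, then by $(*)$ the circuit $\mathbf f^*$ accepts with probability at most $n^{-8}$.
- If $|\Delta|\ge2\Gamma$, choose $j\le\lambda$ with $2\Gamma\le2^{-j}|\Delta|<4\Gamma$. Outside the event in Eq. (4), the distance from $|y^{(j)}|$ to $\rho b$ lies strictly between $\Gamma$ and $5\Gamma$. By $(*)$, $\mathbf f_j$ accepts with probability at most $3n^{-8}$.

So for every $z$,

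$$\Pr\big[\,\mathbf g_w(z)\ne[\,|z|=w\,]\,\big]\le n^{-7}.\tag{5}$$

For a tuple $W=(w_1,\dots,w_k)$ of possible block weights, let $\mathbf h_W$ be the AND, over all $i$, of $n$ independent copies of $\mathbf g_{w_i}$ on the $i$-th block. If $x$ has block weights $W$, then $\mathbf h_W$ accepts $x$ with probability at least $1-kn\cdot n^{-7}\ge1/2$. Otherwise it accepts with probability at most $n^{-7n}$.

Let $\mathbf F$ be the OR of $2n$ independent copies of $\mathbf h_W$ for each $W$ such that $F$ accepts the weight $\sum_iw_i$. There are at most $(n+1)^k\le2^n$ tuples. If $F(x)=1$, then $\mathbf F(x)=0$ with probability at most $2^{-2n}$. If $F(x)=0$, then $\mathbf F(x)=1$ with probability at most $2n\cdot2^n\cdot n^{-7n}\le2^{-2n}$. By the union bound, some outcome of $\mathbf F$ is correct on all $2^n$ inputs.

Each $\mathbf h_W$ is an AND of counters, so it has depth $d-1$ after its top AND gates are merged. Thus $\mathbf F$ has depth $d$ and size $(n+1)^kn^{O(1)}S=2^{O(\lambda n/b)}S$. □

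## 4 Bounds for Majority

Our main theorem is the following.

**Theorem 2.** *Let $m$ have $r\ge2$ distinct prime factors, let $d\ge4$, and put $\kappa=2(r-1)(d-3)+3$. Every symmetric function on $n$ variables, in particular $\mathsf{Maj}_n$, has an $\mathrm{AC}^0[m]$ circuit of depth $d$ and size $\exp(O(n^{1/\kappa}\log^4n))$.*

It is to be compared with the next bound, which is proved in [13] for $q=2$.

**Theorem 3.** *Let $q$ be a prime power and $d\ge4$. Every $\mathrm{AC}^0[q]$ circuit of depth $d$ for $\mathsf{Maj}_n$ has size $\exp(\Omega(n^{1/(2d-4)}))$.*

Since $\kappa\ge2d-3$, the two theorems give the separation at each depth $d\ge4$. In fact, a prime power modulus needs size $\exp(\Omega(n^{1/(\kappa-1)}))$ even in depth $(r-1)(d-3)+3$.

In view of Lemma 1, Theorem 2 only requires the construction of counters. Section 4.1 does this for $m=6$ and $d=4$, where the circuit is easy to describe. Section 4.2 treats all $m$ and $d$, and does not depend on Section 4.1. Theorem 3 is proved in Section 4.3. All three use the following fact from [4] (see Section 5.1).

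**Lemma 4.** *Let $Q$ be a power of a prime $p$. Every function $\{0,1\}^D\to\{0,1\}$ that depends only on the weight modulo $Q$ is a polynomial of degree less than $Q$ over $\mathbb F_p$.*

### 4.1 Construction of Depth Four Circuits Modulo 6

Put $t=\lceil n^{1/5}\rceil$ and $b=t^4$. Choose a power $Q_1$ of 2 and a power $Q_2$ of 3, both in $[t\lambda,3t\lambda]$. Fix $\rho$ and $I$, and let $A$ be the set of integers within distance $\lambda t^2/3$ of $\rho b$. The elements of $A$ are distinct modulo $Q_1Q_2$.

For $a\in A$, Lemma 4 gives integer polynomials $P_1,P_2$ of degree $O(t\lambda)$ such that

$$P_1(y)\equiv[\,|y|\equiv a\bmod Q_1\,]\pmod2,\qquad P_2(y)\equiv[\,|y|\equiv a\bmod Q_2\,]\pmod3.$$

Compute their monomials by AND gates. Let $G_a$ be the $\mathrm{MOD}_6$ gate that tests whether $3(P_1-1)+2(P_2-1)$ is divisible by 6. If $|y|\in A$, then $G_a(y)=[\,|y|=a\,]$. Therefore the circuit

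$$\bigwedge_{a\in A\setminus I}\neg G_a$$

outputs $[\,|y|\in I\,]$ whenever $|y|\in A$. By Eq. (1), it errs under $\mu_\rho$ with probability at most $2e^{-2\lambda^2/9}\le e^{-\lambda^2/5}$.

This is a counter of depth three and size $2^{O(t\lambda^2)}$. Lemma 1 now gives circuits of depth four and size $\exp(O(n^{1/5}\log^2n))$.

### 4.2 Construction for General Depths

Let $p_1,\dots,p_r$ be the prime factors of $m$. We use the following parameters:

- $t=\lceil n^{1/\kappa}\rceil$ and $h=d-4$,
- $b=t^{2r}\cdot(t^{2r-2})^h=t^{\kappa-1}$,
- $Q_i$ is the least power of $p_i$ that is at least $t\lambda$,
- $R=mt\lambda^2$.

Then $\sqrt n\le b<n$ and $n/b\le t$. Also $Q_i\le2^\lambda$ and $\lambda Q_i\le R$ for every $i$.

Place the $b$ variables at the leaves of a tree with levels $0,\dots,h+1$. The leaves have level 0, each node of level $1,\dots,h$ has $t^{2r-2}$ children, and the root has $t^{2r}$ children.

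Let $c_v(y)<2^\lambda$ be the number of ones below the node $v$. A *digit of level $j$* is one of the $\lambda$ binary digits of $c_v$ for a node $v$ of level $j$. For an internal node $v$ and $0\le a<\lambda$, let $s_{v,a}(y)$ be the number of children $u$ of $v$ such that the $a$-th binary digit of $c_u(y)$ is 1. Thus

$$c_v=\sum_{a<\lambda}2^as_{v,a}.\tag{6}$$

Fix $\rho$. If $v$ has $D$ children, the *window* of $s_{v,a}$ is the set of integers within distance $\lambda\sqrt D/3$ of its mean under $\mu_\rho$. Let $T$ be the set of all $y$ for which every $s_{v,a}(y)$ lies in its window.

Different children have disjoint sets of leaves, so $s_{v,a}$ is a sum of $D$ independent bits under $\mu_\rho$. There are fewer than $b$ internal nodes, and Eq. (1) gives

$$\Pr_{y\sim\mu_\rho}[y\notin T]\le2b\lambda e^{-2\lambda^2/9}\le e^{-\lambda^2/5}.\tag{7}$$

From now on, all functions are restricted to $T$. A window below the root has length less than $\lambda t^{r-1}$, and a window at the root has length less than $\lambda t^r$. By the Chinese Remainder Theorem:

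(A) If $v$ is not the root, then $s_{v,a}$ is determined by its residues modulo *any* $r-1$ of $Q_1,\dots,Q_r$.

(B) If $v$ is the root, then the elements of the window of $s_{v,a}$ are distinct modulo $Q_1\cdots Q_r$.

We build the circuit by adding gates. Say that $g:T\to\{0,1\}$ is $(p,j)$-*linear* if, on $T$, it is congruent modulo $p$ to an integer linear combination of the constant 1, the variables, and existing gates of depth at most $j$. No gate needs to compute $g$ itself.

The next lemma lets one layer combine such functions, provided that the modulus changes. It is a form of a standard fact about modular gates (see [5,7,9]), and is proved in Section 5.2.

**Lemma 5.** *Let $p$ be a prime factor of $m$. Suppose that each of $g_1,\dots,g_k$ is $(p',j)$-linear for some prime factor $p'\ne p$ of $m$, which may depend on the function. After adding at most $m^{k+1}$ gates, every function $T\to\{0,1\}$ that is determined by $g_1,\dots,g_k$ is $(p,j+1)$-linear.*

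**Proof of Theorem 2** We first show the following by induction on $j=0,\dots,h$: with $2^{O(t\lambda^4)}$ gates, every product of at most $R$ digits of level $j$ can be made $(p,j+1)$-linear for every prime factor $p$ of $m$.

There are at most $(b\lambda+1)^R=2^{O(t\lambda^3)}$ such products. So it is enough to handle one product and one prime $p$ with $2^{O(t\lambda^4)}$ new gates.

A digit of level 0 is a variable or zero, so it is $(p',0)$-linear for every $p'$. Since $r\ge2$, we can choose $p'\ne p$ and apply Lemma 5 with $k\le R$.

Now let $1\le j\le h$, and let $v$ be a node of level $j$. Consider one bit of the binary representation of $s_{v,a}\bmod Q_i$. By Lemma 4, it is a polynomial over $\mathbb F_{p_i}$ of degree less than $Q_i\le R$ in the digits of level $j-1$. By induction each monomial is $(p_i,j)$-linear, and hence so is this bit.

By (A) and Eq. (6), the count $c_v$ is determined by those bits for which $p_i\ne p$, and there are at most $r\lambda^2$ of them. A product of at most $R$ digits of level $j$ is therefore determined by at most $Rr\lambda^2=O(t\lambda^4)$ such bits. Lemma 5 makes it $(p,j+1)$-linear with $2^{O(t\lambda^4)}$ gates. This finishes the induction.

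It remains to treat the root $v$. Let $\sigma=(\sigma_0,\dots,\sigma_{\lambda-1})$ be a tuple in which each $\sigma_a$ lies in the window of $s_{v,a}$. There are $2^{O(\lambda^2)}$ such tuples. For each $i$, the function

$$\prod_{a<\lambda}[\,s_{v,a}\equiv\sigma_a\bmod Q_i\,]$$

is a polynomial over $\mathbb F_{p_i}$ of degree at most $\lambda Q_i\le R$ in the digits of level $h$. So it is $(p_i,h+1)$-linear. Let $L_i$ be the corresponding linear combination, and add the gate

$$G_\sigma=\Big[\ \sum_{i=1}^r\frac m{p_i}(L_i-1)\equiv0\bmod m\ \Big].$$

Its depth is at most $h+2=d-2$. The congruence says that $\sum_i(L_i-1)/p_i$ is an integer, which holds iff $L_i\equiv1\pmod{p_i}$ for every $i$. By (B), on $T$ we have $G_\sigma=1$ iff $s_{v,a}=\sigma_a$ for every $a$.

Given $I$, let $C_{\rho,I}$ be the AND of $\neg G_\sigma$ over all $\sigma$ with $\sum_a2^a\sigma_a\notin I$. By Eq. (6), it outputs $[\,|y|\in I\,]$ for every $y\in T$. By Eq. (7), it is a $(\rho,I)$-counter. It has depth at most $d-1$ and size $2^{O(t\lambda^4)}$. Since $n/b\le t$, Lemma 1 gives a circuit of depth $d$ and size $2^{O(t\lambda^4)}$. □

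### 4.3 Lower Bound for Prime Power Moduli

We follow the approach of [13], which improves on the Razborov–Smolensky argument at the bottom of the circuit and at its output gate. We give the details because the separation needs the bound for every prime power.

We use two tools. The first is the switching lemma [8], in its decision tree form [6]. A $\theta$-*restriction* leaves each variable free with probability $\theta$ and otherwise fixes it to a uniform bit, independently. There is a constant $c\ge1$ such that, under a $\theta$-restriction, a DNF of width $w$ has decision tree depth at least $k$ with probability at most $(c\theta w)^k$.

The second is an inequality of Nie and Wang [12] (see Section 5.3).

**Lemma 6.** *Let $Y\subseteq\{0,1\}^N$. Over any field, the restrictions to $Y$ of the polynomials of degree at most $k$ form a space of dimension at least $2^{-N}|Y|\sum_{i\le k}\binom Ni$.*

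**Proof of Theorem 3** Let $q$ be a power of the prime $p$. Consider a circuit of depth $d$ and size $S$ for $\mathsf{Maj}_n$, and put $s=\max(3\lambda,\lceil\log_2S\rceil)$. It suffices to show that $s^{2d-4}=\Omega(n)$, so we may assume $s\le n^{1/4}$. Since negations are free, we may also assume that every gate is an OR or a $\mathrm{MOD}_q$ gate.

*Restricting the variables.* First apply a $(1/3)$-restriction. An OR gate of depth one that reads more than $10s$ variables remains nonconstant with probability at most $(2/3)^{10s}\le2^{-5s}$. So, except with probability $2^{-4s}$, every OR gate of depth one now depends on at most $10s$ variables.

Write each OR gate of depth two as $g'\vee g''$, where $g''$ is the OR of the inputs that come from modular gates. Then $g'$ is a DNF of width $10s$. Apply a further $\theta$-restriction with $\theta=1/(20cs)$. Except with probability $2^{-4s}$, every $g'$ has a decision tree of depth at most $5s$.

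By the Chernoff bound, the number $N$ of free variables is $\Omega(n/s)$, except with probability $e^{-\Omega(n/s)}$. Given the set of fixed variables, exactly $\lfloor(n-N)/2\rfloor$ of them are ones with probability at least $1/(n+1)$. This exceeds the sum of the three failure probabilities, so some restriction has all of these properties. Fix it.

The circuit now computes $[\,|y|\ge\tau\,]$ on $y\in\{0,1\}^N$, for an integer $\tau\in[N/2,N/2+1]$. Its last gate computes this function or its negation. In the second case, complementing all variables gives a threshold function with $\tau$ in the same range. So we may assume the first case.

*Replacing gates by polynomials.* We work over $\mathbb F_p$. A modular gate has degree less than $q$ in its inputs, by Lemma 4. An OR of $z_1,z_2,\dots$ can be replaced by

$$1-\prod_{j=1}^k\Big(1-\big(\textstyle\sum_i\alpha_{ij}z_i\big)^{p-1}\Big),\tag{8}$$

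with independent uniform $\alpha_{ij}\in\mathbb F_p$. This is always correct when the OR is 0, and errs with probability $p^{-k}$ otherwise.

Represent the modular gates, the OR gates of depth one and the functions $g'$ exactly. Use Eq. (8) with $k=2s$ for each $g''$ and for the OR gates of larger depth. The last gate is an exception: if it is an OR, use Eq. (8) with $k=1$.

Gates of depth at most two then have degree $O(s)$. Each further layer multiplies the degree by $O(s)$, except that the last gate multiplies it by $O(1)$. We obtain a random polynomial $P$ of degree at most $D=O(s^{d-2})$ such that

$$\Pr[P(y)\ne0]\le2^{-s}\ \text{ if }|y|<\tau,\qquad\Pr[P(y)\ne0]\ge\tfrac12-2^{-s}\ \text{ if }|y|\ge\tau.$$

Put $Y=\{y:P(y)\ne0\}$ and $E=\{y\in Y:|y|<\tau\}$. The mean of $|Y|$ is at least $2^N/5$, so $|Y|\ge2^N/10$ with probability at least $1/10$. By Markov's inequality, $|E|\ge20\cdot2^{N-s}$ with probability at most $1/20$. Fix $P$ such that

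$$|Y|\ge2^N/10,\qquad|E|<20\cdot2^{N-s}.\tag{9}$$

*Bounding the degree.* We show that $(D+1)^2=\Omega(n)$, which implies $s^{2d-4}=\Omega(n)$. If $D\ge\tau$, this follows from $N=\Omega(n^{3/4})$. Otherwise put $k=\tau-1-D\ge0$.

Suppose that a polynomial $H$ of degree at most $k$ vanishes on $E$. Then $PH$ has degree less than $\tau$ and vanishes at every point of weight less than $\tau$. So $PH$ vanishes on the whole cube, since a minimal monomial of its multilinear form would otherwise give a nonzero value at such a point. Hence $H$ vanishes on $Y$.

It follows that the space in Lemma 6 has dimension at most $|E|$. We have $D\le N/2-k\le D+1$, so Eq. (2), Lemma 6 and Eq. (9) give

$$\frac1{N+1}e^{-4(D+1)^2/N}\le2^{-N}\binom Nk\le\frac{|E|}{|Y|}\le200\cdot2^{-s}.$$

Since $s\ge3\lambda$, we have $200(N+1)\le2^{s/2}$. Therefore $(D+1)^2=\Omega(sN)=\Omega(n)$. □

## 5 Appendix

### 5.1 Proof of Lemma 4

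By linearity, it is enough to represent $[\,|z|\equiv a\bmod Q\,]$. Choose $u\ge0$ with $a+u\equiv-1\pmod Q$. By Lucas' theorem, $\binom{|z|+u}{Q-1}$ is 1 modulo $p$ if $|z|+u\equiv-1\pmod Q$, and 0 modulo $p$ otherwise. Moreover,

$$\binom{|z|+u}{Q-1}=\sum_{i<Q}\binom u{Q-1-i}\binom{|z|}i,$$

and $\binom{|z|}i$ is the elementary symmetric polynomial of degree $i$ in $z$. □

### 5.2 Proof of Lemma 5

Let $m'$ be the product of the distinct prime factors of $m$ other than $p$. For each $i$, let $L_i$ be a linear combination that represents $g_i$ modulo a prime $p_i'\ne p$, and put

$$z_i=(m'/p_i')L_i\bmod m'.$$

On $T$ we have $z_i=0$ iff $g_i=0$. So every function determined by $g_1,\dots,g_k$ is a function of $z\in\mathbb Z_{m'}^k$.

We claim that the indicators $[\alpha\cdot z=\beta]$, for $\alpha\in\mathbb Z_{m'}^k$ and $\beta\in\mathbb Z_{m'}$, span all functions $\mathbb Z_{m'}^k\to\mathbb F_p$. As $p$ does not divide $m'$, some extension of $\mathbb F_p$ contains a primitive $m'$-th root of unity $\zeta$. Over this extension, the span contains every character

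$$\zeta^{\alpha\cdot z}=\sum_\beta\zeta^\beta[\alpha\cdot z=\beta].$$

These $(m')^k$ characters are distinct, so they are linearly independent and form a basis. The rank of a matrix does not change under a field extension, which proves the claim.

Each indicator tests a linear congruence modulo $m'$ in the variables and the gates of depth at most $j$. Multiplying by $m/m'$ turns it into a single $\mathrm{MOD}_m$ gate of depth at most $j+1$. We add these $(m')^{k+1}$ gates. □

### 5.3 Proof of Lemma 6

Order the multilinear monomials $y^A=\prod_{i\in A}y_i$ by degree, and lexicographically within each degree. Let $\mathcal A$ be the family of sets $A$ such that $y^A$, as a function on $Y$, is not a linear combination of earlier monomials. These monomials form a basis of the functions on $Y$, so $|\mathcal A|=|Y|$.

Suppose that $A\notin\mathcal A$ and $i\notin A$. Multiply the relation for $y^A$ by $y_i$ and use $y_i^2=y_i$. This expresses $y^{A\cup\{i\}}$ by earlier monomials. Hence $\mathcal A$ is closed under taking subsets, as is the family $\mathcal B$ of all sets of size at most $k$.

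By Kleitman's lemma [10], any two such families satisfy $|\mathcal A\cap\mathcal B|\ge2^{-N}|\mathcal A||\mathcal B|$. The monomials indexed by $\mathcal A\cap\mathcal B$ have degree at most $k$ and are linearly independent on $Y$. □
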